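\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\CJ}{s_{\mathrm{CJ}}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{Detonation waves for the Boltzmann equation of a chemically reacting gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct steady detonation waves for the hard-sphere Boltzmann equation with the exothermic reaction $A_1+A_2\to A_2+A_2$, without any restriction on the heat release or on the amplitude. Every speed above the Chapman--Jouguet speed is the speed of a strong and of a weak detonation, provided that the reaction is slow enough, and the strong detonations converge to Zeldovich--von Neumann--D\"oring profiles. For an arbitrary reaction rate, detonations exist at all large speeds. For fast reactions with small heat release the Chapman--Jouguet prediction fails: every detonation is at least $3/2$ times as fast. The main difficulty is to keep both the shock and the reaction zone away from the inlet of a long slab, for a system that has no $H$-theorem and no comparison principle. We control the shock by a relative entropy flux and the reaction zone by a Liouville theorem for the product.
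\end{abstract}
\maketitle

\section{Introduction}
Rossani and Spiga \cite{RS} extended the Boltzmann equation to gases undergoing a bimolecular reaction $A_1+A_2\rightleftharpoons A_3+A_4$. Relaxation models for slow and for fast reactions followed in \cite{GS} and \cite{GRS}. A main use of these equations is to describe steady plane waves: shocks \cite{GRS}, flames \cite{BCMR} and detonations \cite{CMSZ}. In those works the wave is obtained numerically or from a fluid closure.

Kim, Lee and Yun \cite{KLY} began the existence theory. They solved the stationary problem for both relaxation models in a slab when the Knudsen number is large. A reaction wave lies at the other extreme. It fills the whole line, and it joins two equilibria that are far apart.

The classical theory of detonation \cite{FD} makes two predictions. The least speed of a detonation is the Chapman--Jouguet (CJ) speed, which depends on the heat release but not on the reaction rate. The wave consists of a shock followed by a subsonic reaction zone, as described by Zeldovich, von Neumann and D\"oring (ZND). Both predictions come from fluid equations, which are not valid inside a strong shock, and particle simulations of fast reactions have produced waves faster than the CJ speed \cite{AL}. In this paper we prove that detonation waves exist for the Boltzmann equation itself. We show that both predictions hold in the limit of slow reaction, and that the first can fail for fast reactions.

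We treat the irreversible reaction with $A_2=A_3=A_4$, in which the product carries the reaction forward. Such fronts have been studied in the physics literature, see \cite{LLN}. Some mechanism of this kind is necessary. A Maxwellian contains pairs of molecules above any activation energy, so a fresh gas that can react by itself is never stationary and cannot be the end state of a travelling wave.

Section 2 describes the model and Section 3 states the results. Section 4 contains estimates of the collision operator, and Section 5 estimates the macroscopic parameters of non-reacting flows. We set up a fixed point problem in a slab in Section 6 and solve it in Section 7. In Section 8 we pass to the whole line. Section 9 treats fast reactions.

\section{Boltzmann model for a chemically reacting gas}
\noindent$\bullet$ {\bf Velocity distribution functions:} $f_1(x,v)$ describes the fuel and $f_2(x,v)$ the product, for $x\in\R$ and $v\in\R^3$. We write $f=(f_1,f_2)$ and $h=f_1+f_2$. The molecules are hard spheres of equal diameter and unit mass.\smallskip

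\noindent$\bullet$ {\bf Chemical constants:} A collision of $A_1$ with $A_2$ at relative speed $t$ is reactive with probability $p(t)$, and it then releases the energy $q>0$. The function $p:[0,\infty)\to[0,1]$ is continuous and not identically zero. We measure the rate of the reaction by
\[
[p]=\sup_{t\ge0}\frac{p(t)}{1+t}.
\]
The standard example is $p(t)=\alpha(1-4E_a/t^2)_+$, with steric factor $\alpha\in(0,1]$ and activation energy $E_a>0$. Here $[p]\le\alpha/(1+2\sqrt{E_a})$, which is small if $\alpha$ is small or if $E_a$ is large.\smallskip

\noindent$\bullet$ {\bf Collision integrals:} For two velocities $w,w_*$ and $e\ge0$, put $V=(w+w_*)/2$, $r=|w-w_*|/2$ and $r_e=\sqrt{r^2+e}$. Let $\mathbb E$ denote the mean over $\sigma\in\mathbb S^2$. For a continuous $\chi:[0,\infty)\to[0,1]$, define the symmetric operator $Q^+_{\chi,e}$ by
\[
\int Q^+_{\chi,e}(f,g)\,\varphi\,dv=\iint f(w)g(w_*)\,2r\,\chi(2r)\,\mathbb E\,\varphi(V+r_e\sigma)\,dw\,dw_*.
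\]
Then $Q^+=Q^+_{1,0}$ is the hard-sphere gain term. We set $\nu_g(v)=\int|v-w|g(w)\,dw$ and $\nu=\nu_h$.

\subsection{The stationary equation}
In the frame of the wave the system reads
\begin{equation}\label{eq}
v_1\partial_xf_i=G_i-\nu f_i\qquad(i=1,2),
\end{equation}
where
\[
G_1=Q^+(f_1,h)-Q^+_{p,0}(f_1,f_2),\qquad G_2=Q^+(f_2,h)-Q^+_{p,0}(f_1,f_2)+2Q^+_{p,q}(f_1,f_2).
\]
Note that $G_i\ge Q^+(f_i,f_i)$. The fluxes and the reaction rate are
\[
J_i=\int v_1f_i\,dv,\qquad F=(j,P,E)=\int v_1(1,v_1,|v|^2)h\,dv,\qquad \cS=\int Q^+_{p,q}(f_1,f_2)\,dv.
\]
They satisfy
\begin{equation}\label{cons}
J_2'=-J_1'=\cS\ge0,\qquad F'=(0,0,2q\cS).
\end{equation}

\subsection{End states}
All Maxwellians below have the form $\rho(2\pi T)^{-3/2}\exp(-|v-ue_1|^2/2T)$. A Maxwellian with flux $F$ and $j>0$ satisfies
\begin{equation}\label{RH}
\rho=\frac ju,\qquad T=u\Big(\frac Pj-u\Big),\qquad u=\frac{5P\pm\sqrt{25P^2-16jE}}{8j}.
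\end{equation}
On the set $\mathcal F=\{j,P>0,\ P^2<jE<\frac{25}{16}P^2\}$ both signs give Maxwellians. The upper one is supersonic, meaning $u^2>5T/3$, and the lower one is subsonic.

We choose units so that the fresh gas is the Maxwellian $M_0$ with $(\rho,u,T)=(1,s,1)$, where $s>\sqrt{5/3}$ is the speed of the wave. When a fraction $z\in[0,1]$ of the fuel has burnt, the flux is
\[
F_z=\big(s,\ s^2+1,\ s(s^2+5+2qz)\big),\qquad\text{and}\qquad 25P^2-16jE=(3s^2-5)^2-32qs^2z.
\]
Hence a Maxwellian with flux $F_1$ exists if and only if
\[
s\ge\CJ:=\tfrac13\big(\sqrt{8q}+\sqrt{8q+15}\big).
\]
For $s>\CJ$ we have $F_z\in\mathcal F$ for all $z\in[0,1]$. We denote by $M_z$ the supersonic and by $\widetilde M_z$ the subsonic Maxwellian with flux $F_z$.

\section{Main result}
We use the following notation.\smallskip

\noindent$\bullet$ $C$ and $c$ are positive constants that may change from line to line.\\
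$\bullet$ $\br v=(1+|v|^2)^{1/2}$, $\|g\|_k=\sup_v\br v^k|g(v)|$, and $m_k(g)=\int|v|^kg\,dv$. We write $m_k$ for $m_k(h)$.\\
$\bullet$ $\xi=v-se_1$ is the velocity relative to the fresh gas.\\
$\bullet$ The entropy flux of $h$ relative to a Maxwellian $M$ is
\[
\cE(h|M)=\int v_1\Big(h\log\frac hM-h+M\Big)dv.
\]

\begin{definition}
A \emph{detonation} of speed $s>\sqrt{5/3}$ is a pair of positive continuous functions on $\R\times\R^3$ that solves \eqref{eq} for $v_1\ne0$, is bounded in every norm $\|\cdot\|_k$, and satisfies
\[
\lim_{x\to-\infty}f=(M_0,0),\qquad\lim_{x\to+\infty}f=(0,M_+)
\]
in every norm $\|\cdot\|_k$, for some Maxwellian $M_+$.
\end{definition}

By \eqref{cons}, $M_+$ has flux $F_1$, so $s\ge\CJ$. A detonation with $s>\CJ$ is \emph{strong} if $M_+=\widetilde M_1$ and \emph{weak} if $M_+=M_1$.

\begin{theorem}[Slow reaction]\label{slow}
Let $q>0$ and $\CJ<s_0\le s_1<\infty$. There is $\alpha_0>0$ with the following properties.

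\noindent{\rm(1)} If $[p]\le\alpha_0$, then for every $s\in[s_0,s_1]$ there exist a strong and a weak detonation of speed $s$.

\noindent{\rm(2)} Fix $s\in[s_0,s_1]$, $z_0\in(0,\frac12]$ and a reaction probability $p_0$. The strong detonations $f^\alpha$ for $p=\alpha p_0$ can be chosen so that, as $\alpha\to0$,
\[
f^\alpha(X/\alpha,\cdot)\to\big(1-Z(X),Z(X)\big)N_X\quad\text{in }L^1(\br v^kdv),\ \text{for all }k\text{ and all }X\ne0.
\]
Here $N_X=M_{Z(X)}$ for $X<0$, $N_X=\widetilde M_{Z(X)}$ for $X>0$, and $Z$ is the continuous solution of
\begin{equation}\label{ZND}
sZ'=Z(1-Z)\iint|w-w_*|\,p_0(|w-w_*|)N_X(w)N_X(w_*)\,dw\,dw_*,\qquad Z(0)=z_0.
\end{equation}
\end{theorem}

The limit in (2) is a ZND profile. It has a shock at $X=0$, where an arbitrarily small fraction $z_0$ has burnt. Behind the shock the pressure $P-ju$ falls from the von Neumann spike to its final value.

\begin{theorem}[Arbitrary reaction rate]\label{high}
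For every $q>0$ there is $s_1>\CJ$ such that, for every $p$ and every $s\ge s_1$, there exists a weak detonation of speed $s$.
\end{theorem}

\begin{theorem}[Fast reaction]\label{fast}
There is $\beta>0$ such that, if $q\le\beta$ and $p(t)\ge1-\beta$ for all $t\ge\beta$, then there is no detonation of speed $s\le2$.
\end{theorem}

Since $\CJ<4/3$ for small $q$, the three theorems give the following.

\begin{corollary}
Let $s_{\min}$ be the infimum of the speeds of detonations. Then $\CJ\le s_{\min}<\infty$. For fixed $q$ and $s_0>\CJ$, every $s\ge s_0$ is the speed of a detonation once $[p]$ is small enough. In particular $s_{\min}\to\CJ$ as $[p]\to0$. For fast reactions as in Theorem \ref{fast}, with $\beta$ small, $s_{\min}\ge\frac32\CJ$.
\end{corollary}

\begin{remark}
We do not decide whether a wave exists at exactly the speed $\CJ$, and we do not address uniqueness or stability. When the reaction is not slow, we construct only weak detonations.
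\end{remark}

We obtain the waves as limits of solutions in a slab $[-L,L]$. Two parameters of the boundary data are adjusted: the amount of product at the inlet places the reaction zone, and the pressure at the outlet places the shock. Two things must then be excluded.

First, the shock could attach itself to the inlet and change the upstream state. We follow it with the functional $\Theta=\cE(h|M_z)$, where $z(x)$ is the burnt fraction. There is no $H$-theorem for \eqref{eq}, and $\Theta$ is not monotone. However, for slow reactions $\Theta$ cannot cross upward the gap between its supersonic and subsonic values.

Second, the reaction could travel against the flow and sustain itself at the inlet. By Theorem \ref{fast}, some condition on the rate or on the speed is needed here. We show that the density of the product is controlled by its flux at the inlet; see \eqref{flash}. For slow reactions this follows from a Liouville theorem in an arbitrary non-reacting flow. Both arguments rely on bounds for such flows far from equilibrium (Proposition \ref{apriori}).

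We close this section with the related literature. For the reactive Navier--Stokes equations, detonations were constructed by Gardner \cite{Gar} and by Gasser and Szmolyan \cite{GSz}. Travelling fronts of Fisher--KPP type are known for scalar kinetic equations with bounded velocities \cite{CHS,BCN}; there the gas dynamics is absent. For the non-reacting Boltzmann equation, shock profiles of small amplitude were obtained in \cite{CN,LY,MZ,PZ}. They were recently extended to the Landau equation \cite{ABN}, to non-cutoff kernels \cite{Wyn} and to binary mixtures \cite{DLZ}. These constructions perturb a single Maxwellian and do not apply to detonations. Slab problems with large data go back to Ukai \cite{Ukai} for the BGK model and to Arkeryd and Nouri \cite{AN} for the Boltzmann equation. We know of no earlier existence theorem for detonations of a Boltzmann equation.

Several tools are borrowed. The approximation of a front by normalized problems on bounded intervals is due to Berestycki, Nicolaenko and Scheurer \cite{BNS}. From \cite{AN} we take the measurement of length by mass and the use of entropy dissipation to control slow molecules. The role of the Mach number in the sign of $\cE$ is familiar from half-space problems \cite{BGS}. Section 4 adapts estimates of Carleman, Arkeryd, Lions and Povzner \cite{Car,Ark,Lio,Pov}. Section 9 uses the variational idea of Donsker and Varadhan \cite{DV}.

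\section{Estimates of the collision operator}
\subsection{The gain term}
The law of $V+r_e\sigma$ is $(2\pi r_e)^{-1}\delta(|v-V|^2-r_e^2)\,dv$, and $|v-V|^2-r^2=(w-v)\cdot(w_*-v)$. This gives the Carleman representation
\begin{equation}\label{carl}
Q^+_{\chi,e}(f,g)(v)=\frac1\pi\int\frac{f(w)}{|w-v|}\int_{\Pi(v,w)}g(w_*)\,\chi(2r)\frac r{r_e}\,dS(w_*)\,dw,
\end{equation}
where $\Pi(v,w)$ is the plane $\{w_*:(w-v)\cdot(w_*-v)=e\}$. We take \eqref{carl} as the pointwise definition.

\begin{lemma}\label{gain}
Let $0\le e\le q$, and let $f,g\ge0$ with $\|f\|_6,\|g\|_6<\infty$.

\noindent{\rm(1)} $Q^+_{\chi,e}(f,g)(v)\le C\|f\|_{L^\infty}^{1/2}\,\nu_f(v)^{1/2}\,\|g\|_{L^\infty}^{1/3}\|g\|_{L^1}^{2/3}$.

\noindent{\rm(2)} For fixed $\chi$, $e$ and $A$, the functions $Q^+_{\chi,e}(f,g)$ with $\|f\|_6,\|g\|_6\le A$ are equicontinuous on bounded sets.

\noindent{\rm(3)} For $k\ge6$ and $|v|^2\ge k(1+q)$,
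\[
Q^+_{\chi,e}(f,g)(v)\le\br v^{1-k}\big(\|g\|_k\,\mathcal N_k(f)+\|f\|_k\,\mathcal N_k(g)\big),
\]
where $\mathcal N_k(f)=\frac Ck\|f\|_{L^1}+C_k\|f\|_{L^\infty}^{1/3}m_2(f)^{2/3}|v|^{-1/3}$ and $C$ is absolute.
\end{lemma}
\begin{proof}
Let $\overline Q(f,g)$ be the right side of \eqref{carl} with the weight $\chi r/r_e$ replaced by $1$. It is symmetric and dominates $Q^+_{\chi,e}$.

(1) For $n\in\mathbb S^2$ put $f^\flat(n)=\int_0^\infty|f(v+tn)|\,t\,dt$ and $g^\sharp(n)=\int_\R|\hat g(\tau n)|\,d\tau$. By the Fourier slice theorem, the integral of a continuous $g$ over a plane normal to $n$ is at most $g^\sharp(n)$ in absolute value. Polar coordinates around $v$ give
\begin{equation}\label{slice}
|\overline Q(f,g)(v)|\le\|f^\flat\|_{L^2(\mathbb S^2)}\|g^\sharp\|_{L^2(\mathbb S^2)}.
\end{equation}
This holds for functions of either sign, and it extends to discontinuous $g$ by mollification. Splitting the $t$-integral gives $(f^\flat)^2\le C\|f\|_{L^\infty}\int_0^\infty f(v+tn)t^3dt$, so $\|f^\flat\|_{L^2}^2\le C\|f\|_{L^\infty}\nu_f(v)$. Splitting the $\tau$-integral at $|\tau|=N$ and using the Cauchy--Schwarz inequality and Plancherel's theorem, we get
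\[
\|g^\sharp\|_{L^2}\le CN\|g\|_{L^1}+CN^{-1/2}\|g\|_{L^2}.
\]
Optimizing in $N$ proves (1), also for $\overline Q$.

(2) By (1) and symmetry, restricting $f$ and $g$ to a large ball causes a uniformly small error. On a product of balls the weight $\chi r/r_e$ is a uniform limit of finite sums of products $a(w)a_*(w_*)$ of continuous functions. So it suffices to treat $\overline Q(f,g)$ for bounded $f,g$ supported in a fixed ball. If $g_\eta$ is a mollification of $g$ at scale $\eta$, the splitting above gives
\[
\|(g-g_\eta)^\sharp\|_{L^2}\le C\eta N^2\|g\|_{L^1}+CN^{-1/2}\|g\|_{L^2}.
\]
By \eqref{slice} we may therefore replace $g$ by $g_\eta$. The integrals of $g_\eta$ over planes are bounded and equicontinuous functions of the plane. The claim follows, since $|w-v|^{-1}$ is locally integrable.

(3) On the domain of integration $|v|^2\le|w|^2+|w_*|^2+2e$, so $|w|$ or $|w_*|$ is at least $|v|/2$. By symmetry it suffices to treat the part $|w_*|\ge|v|/2$. If $|w|\le|v|/k$, the plane $\Pi(v,w)$ has distance $d\ge(1-3/k)|v|$ from the origin. Then
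\[
\int_\Pi|w_*|^{-k}dS=\frac{2\pi}{k-2}d^{2-k}\le\frac Ck|v|^{2-k},
\]
which gives the first term of $\mathcal N_k(f)$. If $|w|>|v|/k$, the integral of $|w_*|^{-k}1_{|w_*|\ge|v|/2}$ over the plane is at most $C_k|v|^{2-k}$, and
\[
\int_{|w|>|v|/k}\frac{f(w)}{|w-v|}\,dw\le C\|f\|_{L^\infty}^{1/3}\big(k^2|v|^{-2}m_2(f)\big)^{2/3}.
\]
This gives the second term.
\end{proof}

By (1) and symmetry, on sets bounded in $\|\cdot\|_6$ the gain term is uniformly continuous from $L^1\times L^1$ to $C_{\rm loc}(\R^3)$. We also note that
\begin{equation}\label{small}
Q^+_{p,e}(f,g)\le2[p]\,Q^+_{1,e}(\br\cdot f,\br\cdot g).
\end{equation}

\begin{lemma}\label{povzner}
$\int|v|^4\big(Q^+(h,h)-\nu h\big)dv\le-\frac16m_0m_5+Cm_0^{-3}m_1^5$, where $C$ is absolute.
\end{lemma}
\begin{proof}
We have $\mathbb E|V+r\sigma|^4=(|V|^2+r^2)^2+\frac43r^2|V|^2$ and $r|V|\le(|w|^2+|w_*|^2)/4$. Hence
\[
2\,\mathbb E|V+r\sigma|^4-|w|^4-|w_*|^4\le-\tfrac13(|w|^4+|w_*|^4)+\tfrac43|w|^2|w_*|^2.
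\]
Since $|w|-|w_*|\le2r\le|w|+|w_*|$, the integral is at most $-\frac13m_0m_5+\frac13m_4m_1+\frac43m_3m_2$. Now use $m_2m_3\le m_1m_4$, $m_4\le m_0^{1/5}m_5^{4/5}$ and Young's inequality.
\end{proof}

Collisions commute with translations in velocity, so these lemmas hold with $\xi$ in place of $v$. In the next lemma and in Lemma \ref{growth}, norms and moments are taken in $\xi$. Given $C_0,\nu_0>0$, we say that $h$ is \emph{controlled} if
\begin{equation}\label{ctrl}
\int\br\xi^2h\,dv\le C_0,\qquad\inf_v\frac{\nu(v)}{\br\xi}\ge\nu_0.
\end{equation}
It is \emph{strictly controlled} if both inequalities are strict.

\begin{lemma}\label{barrier}
Let $\gamma(\xi)$ be a Gaussian. There is a function $b\ge\gamma$ of $|\xi|$, depending only on $C_0,\nu_0,\gamma,q$, such that $\|b\|_k<\infty$ for all $k$ and
\[
G_1+G_2\le\nu b\quad\text{whenever $h\le b$ and $h$ is controlled.}
\]
\end{lemma}
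\begin{proof}
We have $G_1+G_2\le Q^+_{1,0}(h,h)+Q^+_{1,q}(h,h)$. If $h\le B$ is controlled, Lemma \ref{gain}(1) bounds this by $CB^{5/6}C_0^{2/3}\nu_0^{-1/2}\nu$. Fix $B\ge\sup\gamma$ so large that this is at most $B\nu$. Next choose $k_0\ge7$ and, for integers $k\ge k_0$, numbers $R_k$ such that $BR_k^k\ge\|\gamma\|_k$ and such that, for $\br\xi\ge R_k$, Lemma \ref{gain}(3) applies and
\begin{equation}\label{Nk}
\mathcal N_k(h)\le\nu_0/24\quad\text{for all controlled }h\le B.
\end{equation}
Put $b=B\min\{1,\inf_{k\ge k_0}(R_k/\br\xi)^k\}$, and let $h\le b$ be controlled. The bound $G_1+G_2\le\nu B(R_k/\br\xi)^k$ follows from Lemma \ref{gain}(3) if $\br\xi\ge R_k$, and from $G_1+G_2\le\nu B$ otherwise.
\end{proof}

\subsection{Flows}
A \emph{flow} on a closed interval $I$ is a pair $f\in C(I;L^1)^2$ of nonnegative functions, invariant under rotations about the $v_1$-axis, that solves \eqref{eq} for every $v$ with $v_1\ne0$ and satisfies
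\begin{equation}\label{flow}
\sup_x\|h(x)\|_k<\infty\ \text{ for all }k,\qquad\inf_{x,v}\nu/\br v>0.
\end{equation}
Its \emph{inflow} at a finite endpoint is its restriction to the velocities that enter $I$. Here we allow $p\equiv0$. In that case we call $h$ an \emph{inert flow}. It solves $v_1\partial_xh=Q^+(h,h)-\nu h$, and each $f_i$ solves the linear equation
\begin{equation}\label{lin}
v_1\partial_xg=Q^+(g,h)-\nu g.
\end{equation}
For any flow, $G_i$ and $\nu$ are continuous in $(x,v)$, and for $(x-y)v_1\ge0$,
\begin{equation}\label{mild}
f_i(x,v)=e^{-\frac1{v_1}\int_y^x\nu}f_i(y,v)+\frac1{v_1}\int_y^xe^{-\frac1{v_1}\int_{x'}^x\nu}G_i(x',v)\,dx'.
\end{equation}

\begin{lemma}\label{pos}
Each component $f_i$ of a flow either vanishes identically, or $G_i>0$ and $f_i>0$ at all interior points $x$ (the latter for $v_1\ne0$).
\end{lemma}
\begin{proof}
Suppose $f_i(x,\cdot)\ne0$ at an interior point $x$. Then $U=\{v:G_i(x,v)>0\}$ is open and nonempty, and by \eqref{mild} $f_i(x,\cdot)>0$ on $U\cap\{v_1\ne0\}$. If $U$ contains a ball, then $Q^+(f_i,f_i)>0$ on the concentric ball with $\sqrt2$ times the radius. Hence $U=\R^3$. By \eqref{mild}, $f_i(x',\cdot)\ne0$ at every other point $x'$, where the same argument applies.
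\end{proof}

\begin{lemma}\label{comp}
Let $f^n$ be flows that satisfy \eqref{flow} uniformly, with reaction probabilities such that either $p_n=p$ or $[p_n]\to0$. Suppose that their intervals exhaust an unbounded closed interval $I$. If $I$ has a finite endpoint, suppose that they share it and that the inflows there converge locally uniformly. Then a subsequence converges in every $L^1(\br v^kdv)$, locally uniformly in $x$, to a flow on $I$ with probability $p$ or $0$, respectively.

The same holds, with $k\le3$, for constant multiples $g_n$ of $f^n_2$ and for solutions $g_n$ of \eqref{lin}, provided that $\limsup_n\sup_{|x|\le X}\|g_n(x)\|_7$ is bounded independently of $X$.
\end{lemma}
\begin{proof}
By the equation, $f^n$ is equi-Lipschitz in $x$ on compact subsets of $\{v_1\ne0\}$, and so it is equicontinuous in $x$ with values in $L^1$. By Lemma \ref{gain}, $G^n_i$ and $\nu^n$ are locally equicontinuous in $(x,v)$. When $[p_n]\to0$, this holds up to reactive terms that tend to zero by \eqref{small}. So they converge locally uniformly along a subsequence. In \eqref{mild} we take for $y$ the endpoint or a distant point, in which case the first term is uniformly small. It follows that $f^n$ converges for each $v$ with $v_1\ne0$, locally uniformly in $x$. Dominated convergence completes the proof. The argument for $g_n$ is identical.
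\end{proof}

Fluxes, $\nu/\br v$ and $\cE(h|M)$ pass to the limit under this convergence.

\section{Estimates of the macroscopic parameters}
This section concerns Maxwellians and inert flows. The flux $F$ of an inert flow is constant.

\subsection{The entropy flux}
For Maxwellians $M$ and $M'$, direct integration gives
\begin{equation}\label{EM}
\cE(M'|M)=u'\mathcal H+\frac{(u'-u)(\rho'T'-\rho T)}T,
\end{equation}
where
\[
\mathcal H=\rho'\log\frac{\rho'}\rho-\rho'+\rho+\frac{3\rho'}2\Big(\frac{T'}T-1-\log\frac{T'}T\Big)+\frac{\rho'(u'-u)^2}{2T}.
\]

\begin{lemma}\label{maxw}
{\rm(1)} If $M$ and $\widetilde M$ are the supersonic and subsonic Maxwellians with flux $F\in\mathcal F$, then $\cE(\widetilde M|M)<0$.

\noindent{\rm(2)} If $M$ is supersonic with $u>0$, then $\cE(M'|M)>0$ for all $M'\ne M$ near $M$, locally uniformly in $M$.
\end{lemma}
\begin{proof}
(1) As the fluxes agree, $\cE(\widetilde M|M)$ is $j$ times the jump of $\log(\rho T^{-3/2})$. By \eqref{RH} this equals $j\,(5\operatorname{artanh}t-3\operatorname{artanh}\frac{5t}3)$, with $t=\sqrt{25P^2-16jE}/5P\in(0,\frac35)$. It is negative by the strict convexity of $\operatorname{artanh}$.

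(2) Put $a=\rho'/\rho-1$, $\theta=T'/T-1$ and $y=(u'-u)/\sqrt T$. The quadratic part of \eqref{EM} is
\[
\tfrac12\rho u\big(a^2+\tfrac32\theta^2+y^2\big)+\rho\sqrt T\,y(a+\theta).
\]
Since $(a+\theta)^2\le\frac53(a^2+\frac32\theta^2)$, it is positive definite when $u>\sqrt{5T/3}$.
\end{proof}

Write $h',h'_*$ for the values of $h$ at $V\pm r\sigma$, and $h,h_*$ for its values at $w,w_*$. The entropy dissipation is
\[
D=\frac14\iint2r\,\mathbb E\Big[(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}\Big]dw\,dw_*.
\]

\begin{lemma}\label{Hthm}
Let $h$ be an inert flow on $I$. Then $\frac d{dx}\cE(h|M)=-D$ for every Maxwellian $M$. If $j>0$, then $h$ converges at each infinite end of $I$ to a Maxwellian with flux $F$. If $I=\R$ and the two limits agree, then $h$ is constant.
\end{lemma}
\begin{proof}
By Lemma \ref{pos} we may multiply the equation by $\log(h/M)$. We integrate over $v$ and over a compact interval. All terms are absolutely integrable, except possibly $Q^+(h,h)(\log h)_-$. This term has a sign, so the identity shows that it is integrable too. The usual symmetrization gives the first claim.

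Since $\cE(h|M)$ is monotone and bounded, it is constant on any limit of translates of $h$ at an infinite end. Such a limit has $D=0$. So it takes values among the Maxwellians with flux $F$, of which there are at most two. The set of limit points of $h(x)$ is connected, hence it is a single Maxwellian. If the two limits agree, then $D=0$ on $\R$, and $h$ is constant for the same reason.
\end{proof}

\subsection{Density, energy and collision frequency}
It is essential that the next bounds do not depend on the constants in \eqref{flow}.

\begin{proposition}\label{apriori}
Let $\mathcal K\subset\mathcal F$ be compact and let $\gamma$ be a Gaussian. Let $h$ be an inert flow on an unbounded interval $I$, with $F\in\mathcal K$, inflow at most $\gamma$, and $\int_ID\,dx\le D_0$. Then
\[
\int\br v^2h\,dv\le C,\qquad\nu\ge c\br v\qquad\text{on }I,
\]
where $C$ and $c$ depend only on $\mathcal K$, $\gamma$ and $D_0$.
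\end{proposition}
\begin{proof}
Write $\rho=m_0$, $G=Q^+(h,h)$ and $v'=V+r\sigma$. For an interval $K\subset I$, put $|K|_\rho=\int_K\rho\,dx$. The Cauchy--Schwarz inequality gives $\rho\ge j^2/P\ge c$, and axial symmetry gives
\begin{equation}\label{nulow}
\nu(v)\ge|\rho v-je_1|.
\end{equation}
We use two facts about the uniform measure $\mathbb P$ on a sphere. The component $v'_1$ is uniformly distributed on an interval of length $2r$. Also $\mathbb P(|v'|\le t)\le t^2/r^2$, because a ball of radius $2t$ centred on the sphere cuts out an area of at most $4\pi t^2$.\smallskip

\noindent\emph{Step 1: Molecules with nearly transverse velocity.} For $0<\eta\le\frac12$ let $\Gamma=\{|v_1|\le\eta|v|\}$, and let $m_k^\Gamma=\int_\Gamma|v|^kh$. By \eqref{nulow}, $\nu\ge\rho|v|/2$ on $\Gamma$. Since $|v'|\le|w|+|w_*|$, we have $\mathbb P(v'\in\Gamma)\le\eta(|w|+|w_*|)/r$. Hence, with absolute $C$,
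\begin{equation}\label{cone}
\int_\Gamma|v|^k\nu h\ge\tfrac12\rho\,m^\Gamma_{k+1}\quad(k=-1,1,4),\qquad\int_\Gamma|v|^kG\le C\eta\rho\,m_{k+1}\quad(k=1,4).
\end{equation}
Newton's theorem gives $\mathbb E|v'|^{-1}\le1/r$. To estimate $\mathbb E[|v'|^{-1}1_\Gamma(v')]$, consider the ranges $|v'|\le\eta^{1/3}r$, $|v'|\ge\eta^{-1/3}r$, and the range between. They contribute at most $2\eta^{1/3}/r$, $\eta^{1/3}/r$ and $\eta^{1/3}/r$. Therefore
\begin{equation}\label{neg}
\int|v|^{-1}G\le2\rho^2,\qquad\int_\Gamma|v|^{-1}G\le8\eta^{1/3}\rho^2.
\end{equation}

\noindent\emph{Step 2: Moments in the mean.} We have $m_1\le m_1^\Gamma+\eta^{-1}(\rho P)^{1/2}$ and $(m_1^\Gamma)^5\le\rho^4m_5^\Gamma$. Lemma \ref{povzner} and $\rho\ge c$ then give
\[
\int|v|^4(G-\nu h)\le\rho\big(-\tfrac16m_5+C_1m_5^\Gamma+C_\eta\big),
\]
with $C_1$ absolute. Also $m_2^\Gamma\ge m_2-P/\eta^2$. Put
\[
\varphi=|v|^4(1+2C_11_\Gamma)+|v|1_\Gamma,\qquad Y=\int v_1\varphi h\,dv.
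\]
For a small absolute $\eta$, \eqref{cone} yields
\[
Y'\le\rho\big(C-\tfrac1{12}(m_2+m_5)\big),\qquad|Y|\le C(m_2+m_5).
\]
So $Y'\le-1$ wherever $|Y|$ exceeds some constant $C$. A large positive value of $Y$ would thus grow toward the left, and a large negative value would decrease toward the right. At an infinite end this contradicts the boundedness of $Y$. At a finite end it contradicts the bound on the inflow. Hence $|Y|\le C$, and
\begin{equation}\label{mean}
\int_K\rho\,(m_2+m_5)\,dx\le C(1+|K|_\rho)\quad\text{for all intervals }K\subset I.
\end{equation}

\noindent\emph{Step 3: Good points.} Let $\ell\in(0,1)$ be an absolute constant, to be fixed in Step 4. By \eqref{mean}, every interval with $|K|_\rho=\ell$ contains a point where $m_2+m_5+D/\rho\le N$, with $N=C/\ell$. We call such points \emph{good}, and we claim that $\rho\le C$ at good points. We have
\[
c\le E\le m_3\le d\,m_2+R^{-2}m_5+R^3\int_{d\le|v|\le R}h.
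\]
For suitable $d$ and $R$ depending on $N$, the shell $\{d\le|v|\le R\}$ therefore carries mass at least $c$. The ball $\{|v|\le d/2\}$ carries mass at least $\rho-C$. Let $\Sigma$ be the set of $(w,w_*,\sigma)$ with $w$ in the shell, $w_*$ in the ball, and $|V\pm r\sigma|>d/8$. For such $w,w_*$ we have $d/4\le r\le R$, so the last condition holds with probability at least $1/2$. With respect to the collision-invariant measure $2r\,dw\,dw_*\,d\sigma/4\pi$,
\[
A:=\int_\Sigma hh_*\ge c(\rho-C),\qquad A':=\int_\Sigma h'h'_*\le2R\Big(\int_{|v|>d/8}h\Big)^2\le C.
\]
Jensen's inequality gives $N\rho\ge D\ge\frac14(A-A')\log(A/A')$. This bounds $\rho$.\smallskip

\noindent\emph{Step 4: The density in $L^2$.} Every interval of $\rho$-length at most $\ell$ lies in an interval $K$ with $|K|_\rho\le3\ell$ whose ends are good points or the endpoint of $I$. Let $h_{\rm in}$ be the inflow into $K$. Then $\int|v_1|(|v|^{-1}+\br v^4)h_{\rm in}\le N'$, for a constant $N'$. For each $v$ and $x\in K$, the equation gives
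\begin{equation}\label{bal}
\max\Big\{|v_1|h(x,v),\ \int_K\nu h\,dx\Big\}\le|v_1|h_{\rm in}(v)+\int_KG\,dx.
\end{equation}
Let $S=\int_K\rho^2dx$, and take a new value of $\eta$. From \eqref{cone}, \eqref{neg} and \eqref{bal},
\[
\tfrac12\int_K\rho\,m_0^\Gamma\,dx\le N'+8\eta^{1/3}S,\qquad\rho-m_0^\Gamma\le\frac1\eta\int\frac{|v_1|}{|v|}h\le\frac{N'+2S}\eta.
\]
Thus $S\le2N'+16\eta^{1/3}S+3\ell\eta^{-1}(N'+2S)$. With $\eta=64^{-3}$ and $\ell=\eta/24$ we get $S\le C$.

By \eqref{bal} and \eqref{mean}, and since $\int\br v^4G\le C\rho(\rho+m_5)$, it follows that
\begin{equation}\label{absflux}
\int|v_1|\br v^4h\,dv\le C\quad\text{on }I.
\end{equation}
Moreover $\int_K\rho^2\le C(1+|K|_\rho)$ for every interval $K$. The Cauchy--Schwarz inequality and \eqref{mean} now give
\begin{equation}\label{unit}
\int_K\rho\,(\rho+m_2)\,dx\le C\quad\text{for all intervals $K$ of length one.}
\end{equation}

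\noindent\emph{Step 5: The collision frequency.} For any $v\in\R^3$, axial symmetry, H\"older's inequality and \eqref{absflux} give
\begin{align*}
c\le jE-P^2&=\tfrac12\iint w_1w_{*1}|w-w_*|^2hh_*\le C\int|w_1||w-v|^2h\,dw\\
&\le C\nu(v)^{1/3}\Big(\int|w_1|^{3/2}|w-v|^{5/2}h\,dw\Big)^{2/3}\le C\nu(v)^{1/3}\br v^{5/3}.
\end{align*}
This bounds $\nu$ from below on bounded sets. With \eqref{nulow} we obtain $\nu\ge c\br v$.\smallskip

\noindent\emph{Step 6: Pointwise bound.} Let $W=\int\br v^2h\,dv$. Since $v'_1$ is uniformly distributed, we have $\int\br v^2\psi(v_1)G\,dv\le2\rho W\int_\R\psi$ for all $\psi\ge0$. Using \eqref{absflux} for $|v_1|>1$, and \eqref{mild} with Step 5 for $|v_1|\le1$, we find
\[
W(x)\le C+C\int_I\omega(x-y)\,(\rho W)(y)\,dy,\qquad\omega(t)=\int_0^1e^{-c|t|/a}\,\frac{da}a\le C|t|^{-1/8}e^{-c|t|/2}.
\]
By \eqref{unit}, $\rho W$ is bounded in $L^1$ on unit intervals. Young's inequality shows that $W$ is bounded in $L^4$ on unit intervals. Then $\rho W\le W^2$ is bounded in $L^2$ on unit intervals, and a second application bounds $W$ in $L^\infty$.
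\end{proof}

\subsection{A Liouville theorem}
\begin{lemma}\label{liou}
Let $h$ be an inert flow with $j>0$ on an unbounded interval $I$. Let $g\ge0$ be a solution of \eqref{lin} that is bounded in $\|\cdot\|_7$, and let $J=\int v_1g\,dv$, which is constant.

\noindent{\rm(1)} We have $J\ge0$. If $I=\R$, then $g=(J/j)h$.

\noindent{\rm(2)} Suppose that $J=0$. Suppose also that the inflow of $g$ is a constant multiple of that of $h$ at a left endpoint, and is zero at a right endpoint. Then $g=0$.
\end{lemma}
\begin{proof}
For $\theta>0$ the function $u=g-\theta h$ also solves \eqref{lin}. Put $Y_\theta=\int v_1u_+\,dv$. Since $\int\nu u_+=\int Q^+(u_+,h)$,
\[
Y_\theta'\le\int\big(Q^+(u,h)\big)_+-\int Q^+(u_+,h)=-\int\min\{Q^+(u_+,h),Q^+(u_-,h)\}.
\]
By \eqref{carl} and $h>0$, the right side is negative unless $u(x,\cdot)$ has one sign. So if every $Y_\theta$ is constant, then $g(x,\cdot)$ is a multiple of $h(x,\cdot)$, and comparing fluxes gives $g=(J/j)h$.

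Each $Y_\theta$ is monotone and bounded. Hence this conclusion applies to every limit of translates of $(g,h)$ at an infinite end. Therefore $J\ge0$, and $Y_\theta\to(J-\theta j)_+$ at each infinite end. If $I=\R$, every $Y_\theta$ is thus constant. This proves (1).

Now let $J=0$, so that $Y_\theta\to0$ at the infinite end. If $I=(-\infty,0]$, the zero inflow gives $Y_\theta(0)\ge0$, so $Y_\theta$ is constant and $g=0$. If $I=[0,\infty)$, monotonicity gives $Y_\theta(0)\ge0$. Let the inflow be $ah$. If $a>0$, take $\theta<a$. Then at $x=0$ the function $u_-$ vanishes for $v_1>0$, although $\int v_1u_-=Y_\theta(0)+\theta j>0$. This is impossible, so $a=0$. Then $Y_\theta(0)\le0$, every $Y_\theta$ is constant, and $g=0$.
\end{proof}

\section{Fixed point set-up}
We treat two regimes together. Regime (S) is that of Theorem \ref{slow}, where $s\in[s_0,s_1]$ and $[p]$ is small. Regime (H) is that of Theorem \ref{high}, where $s$ is large. Let $\pr(t)=\min\{1,\max\{0,t\}\}$. For a function $f$ on $[-L,L]\times\R^3$, define
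\[
z(x)=\pr\Big(\frac{J_2(x)-J_2(-L)}s\Big),\qquad\Theta(x)=\cE\big(h(x)\,|\,M_{z(x)}\big).
\]
We solve \eqref{eq} with the boundary conditions
\begin{equation}\label{bc}
f(-L,v)=(1-\delta,\delta)M_0\quad(v_1>0),\qquad f(L,v)=(\lambda M_\zeta,0)\quad(v_1<0),
\end{equation}
where $\delta\in[0,1]$. In (S) we take $\zeta=z(L)$ and $\lambda\in[1,\Lambda]$. In (H) we take $\zeta=0$ and $\lambda=1$. In (S) these conditions imply
\begin{equation}\label{ends}
\Theta(-L)\le0,\qquad\Theta(L)\ge-(\lambda\log\lambda-\lambda+1)\int|v_1|M_\zeta\,dv.
\end{equation}

\noindent$\bullet$ {\bf Constants in (S).} All choices are uniform in $s\in[s_0,s_1]$ and $z\in[0,1]$. By Lemma \ref{maxw} there are $\epsilon>0$ and $\epsilon_0\in(0,\frac14)$ with two properties. The vectors $F$ with $|F-F_z|\le(1+2q)\epsilon_0$ lie in a compact set $\mathcal K\subset\mathcal F$. Every Maxwellian $M$ with such a flux satisfies
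\begin{equation}\label{gap}
-3\epsilon\le\cE(M|M_z)\le0\quad\Longrightarrow\quad M=M_z.
\end{equation}
In particular $\cE(\widetilde M_z|M_z)<-3\epsilon$. Choose $\Lambda>1$ with $\Lambda\int_{v_1<0}v_1^2M_z>s^2+2$, and a Gaussian $\gamma(\xi)\ge\Lambda M_z$. Let $D_0/2$ be a bound for $\Lambda^2\int|v_1|M_z$ and for all the values $|\cE(M|M_z)|$ with $M$ as above. Finally, choose $C_0$ and $\nu_0$ so that the inert flows of Proposition \ref{apriori} are strictly controlled.\smallskip

\noindent$\bullet$ {\bf Constants in (H).} We take $\gamma=M_0$. The constants $C_0$ and $\nu_0$ depend only on $q$ and are fixed in Lemma \ref{lemH}.\smallskip

In both regimes $b$ is given by Lemma \ref{barrier}. Our solution space is the closed convex set
\[
\Omega=\Big\{(f,\delta)\in C([-L,L];L^1)^2\times[0,1]:\ f_i\ge0,\ f_i\text{ axially symmetric},\ h\le b\Big\}.
\]
Let $\cO\subset\Omega$ be the relatively open subset defined by the following conditions. In (H) only the first is imposed.\smallskip

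$(\mathcal A)$ $h(x,\cdot)$ is strictly controlled for all $x$.

$(\mathcal B)$ $|F(-L)-F_0|<\epsilon_0$.

$(\mathcal C)$ $\Theta(0)>-2\epsilon$.\smallskip

Fix $z_0\in(0,\frac12]$. Let $t\in[0,3]$ in (S) and $t\in[0,2]$ in (H), and put
\[
\kappa=\pr(t),\qquad p_t=\pr(t-1)\,p,\qquad\lambda=1+(\Lambda-1)\pr(t-2),
\]
with $\lambda=1$ in (H). Thus we switch on first the collisions, then the reaction, and then the outlet pressure. For $(f,\delta)\in\overline\cO$ define $\Phi_t(f,\delta)=(\phi,\delta')$ as follows. We set
\[
\delta'=\pr\big(\kappa\,(\delta+z_0-J_2(0)/s)\big),
\]
and we let $\phi$ solve
\[
v_1\partial_x\phi_i=\kappa\,(G_i-\nu\phi_i).
\]
Here $G_i$, $\nu$, $J_2$ and $\zeta$ are computed from $f$, with probability $p_t$. The boundary conditions are \eqref{bc}, with $\delta'$ in place of $\delta$ and $\kappa\zeta$ in place of $\zeta$.

\begin{lemma}\label{alt}
The map $\Phi$ is continuous in $(t,f,\delta)$, and its range is a relatively compact subset of $\Omega$. If $\Phi_t$ has no fixed point on $\partial\cO$ for any $t\in[0,\bar t\,]$, then $\Phi_{\bar t}$ has a fixed point in $\cO$.
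\end{lemma}
\begin{proof}
Lemma \ref{barrier} and formula \eqref{mild} for $\phi$ give $\phi_i\ge0$ and $\phi_1+\phi_2\le b$. By Lemma \ref{gain} and the same formula, $\phi$ is equicontinuous on compact subsets of $[-L,L]\times\{v_1\ne0\}$, and it depends continuously on $(t,f,\delta)$ there. With the bound $b$ this proves the first claim.

The map $\Phi_0$ is the constant $((M_0,0),0)$, which lies in $\cO$ by the choice of $C_0$ and $\nu_0$. The second claim is then the Leray--Schauder alternative, whose proof we recall. Take a continuous $\tau:\Omega\to[0,\bar t\,]$ that vanishes outside $\cO$ and equals $\bar t$ on the closed set of all fixed points of the maps $\Phi_t$, $t\le\bar t$. Extend $a\mapsto\Phi_{\tau(a)}(a)$ by the constant $\Phi_0$ outside $\cO$, and apply Schauder's theorem.
\end{proof}

\section{Fixed points of $\Phi$}
We call a flow on $[-L,L]$ \emph{admissible} if it satisfies \eqref{bc}, $h\le b$, $h$ is controlled and, in (S), $|F(-L)-F_0|\le\epsilon_0$. For $t\ge1$, the fixed points of $\Phi_t$ in $\overline\cO$ are admissible flows with probability $p_t$. Write $\rho_2=\int f_2\,dv$. Our main aim is the estimate
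\begin{equation}\label{flash}
\rho_2(x)\le Ce^{x+L}J_2(-L)\qquad(-L\le x\le L).
\end{equation}
It implies that no product is present unless some enters at the inlet.

\begin{lemma}\label{growth}
Let $f$ be admissible, let $0<\mu\le\nu_0/2$, and put $S=\max_xe^{-\mu(x+L)}\rho_2(x)$. Then
\[
f_2\le CSe^{\mu(x+L)}\br\xi^{-k_0},\qquad J_2(x)\le J_2(-L)+C[p]\,\mu^{-1}Se^{\mu(x+L)},
\]
where $C$ depends only on $C_0,\nu_0,\gamma,q$.
\end{lemma}
\begin{proof}
Put $g=e^{-\mu(x+L)}f_2$, $k=k_0$ and $A=\sup_x\|g\|_k<\infty$. Then
\[
v_1\partial_xg+(\nu+\mu v_1)g\le Q^+_{1,0}(h,g)+2Q^+_{1,q}(h,g),
\]
and $\nu+\mu v_1\ge\nu/2$, because $v_1\ge-|\xi|$. We claim that the right side is at most $\nu\br\xi^{-k}(A/4+CS)$. For large $|\xi|$ this follows from Lemma \ref{gain}(3), \eqref{Nk} and $\mathcal N_k(g)\le CS+CA|\xi|^{-1/3}$. For bounded $|\xi|$, Lemma \ref{gain}(1) gives the bound $CA^{1/3}S^{2/3}$, and we apply Young's inequality.

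The inflow of $g$ is $\delta M_0$ on the left, where $\delta\le2\rho_2(-L)\le2S$, and zero on the right. Integrating along characteristics gives $A\le A/2+CS$, which is the first bound. It implies $\cS\le C[p]Se^{\mu(x+L)}$, and the second bound follows from \eqref{cons}.
\end{proof}

\subsection{Slow reaction}
\begin{lemma}\label{lemS}
In {\rm(S)} there are $\alpha_0,L_0,C>0$ such that, for $[p]\le\alpha_0$ and $L\ge L_0$, every admissible flow has the following properties.

\noindent{\rm(1)} Condition $(\mathcal A)$ holds.

\noindent{\rm(2)} If $x\le x'$, $i\in\{2,3\}$ and $\Theta(x)\le-i\epsilon$, then $\Theta(x')<-(i-1)\epsilon$.

\noindent{\rm(3)} If $\Theta(0)\ge-2\epsilon$, then $(\mathcal B)$ holds.

\noindent{\rm(4)} Estimate \eqref{flash} holds.
\end{lemma}
\begin{proof}
Consider a sequence of admissible flows with $[p_n]\le1/n$ and $L_n\ge n$. We pass to subsequences freely, so that $s_n$, $\delta_n$, $\lambda_n$, $\zeta_n$ and $F(-L_n)$ converge. Given points $x_n$, Lemma \ref{comp} provides a limit of the flows translated by $x_n$. If an endpoint stays within bounded distance of $x_n$, we translate by that endpoint instead. The limit is an inert flow on an unbounded interval, with $j>0$. On it $z$ is constant, so $\Theta=\cE(h|M_z)$ is nonincreasing.

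Both components of the limit solve \eqref{lin}, so $J_1,J_2\ge0$ by Lemma \ref{liou}(1). Applying this at $x_n$ and at $-L_n$, we obtain
\[
0\le\lim\big(J_2(x_n)-J_2(-L_n)\big)\le j\le s+\epsilon_0.
\]
By \eqref{cons}, the flux of the limit satisfies $|F-F_z|\le(1+2q)\epsilon_0$. At an infinite end, $\Theta$ tends to $\cE(M|M_z)$ for a Maxwellian $M$ with this flux. At a finite end we have \eqref{ends}. Hence $\int D\le D_0$. We now show that none of the assertions can fail along the sequence.

(1) By Proposition \ref{apriori}, every such limit is strictly controlled. So equality in \eqref{ctrl} cannot occur at points $x_n$ for large $n$.

(2) If this fails, there are intervals $[x_n,x'_n]$ on which $\Theta\ge-i\epsilon$, with $\Theta(x_n)=-i\epsilon$ and $\Theta(x'_n)=-(i-1)\epsilon$. If their lengths are bounded, the limit contradicts the monotonicity of $\Theta$. Otherwise the limit has $\Theta\equiv-i\epsilon$ on a right half-line. Its limiting Maxwellian then contradicts \eqref{gap}.

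(3) By (2), $\Theta>-3\epsilon$ on $[-L_n,0]$. The limit at $x_n=-L_n$ is a flow on $[0,\infty)$ with $z=0$ and $-3\epsilon\le\Theta\le0$. By \eqref{gap} it tends to $M_0$, so its flux is $F_0$. Thus $|F(-L_n)-F_0|\to0$.

(4) Suppose that \eqref{flash} fails with $C=n$. Then $f_2\not\equiv0$. Apply Lemma \ref{growth} with $\mu=n^{-1/2}$. We have $S>0$ and $J_2(-L_n)\le S/n$. Let $x_n$ be a point where the maximum $S$ is attained, and put $g_n=f_2(x_n+\cdot)/\rho_2(x_n)$. Since $\rho_2(x_n)\ge S$, the lemma gives
\[
g_n\le Ce^{\mu x}\br\xi^{-k_0},\qquad\int g_n(0,v)\,dv=1,\qquad\int v_1g_n(0,v)\,dv\le n^{-1}+Cn^{-1/2}.
\]
By Lemma \ref{comp} and \eqref{small}, $g_n$ converges to a nonzero solution $g\ge0$ of \eqref{lin} that is bounded in $\|\cdot\|_7$ and has flux $J\le0$. Its inflow is a multiple of $M_0=h$ at a left endpoint and is zero at a right endpoint. This contradicts Lemma \ref{liou}.
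\end{proof}

\subsection{High speed}
\begin{lemma}\label{lemH}
In {\rm(H)} there are $C_0,\nu_0,s_1$, depending only on $q$, such that the following holds for $s\ge s_1$.

\noindent{\rm(1)} Every admissible flow satisfies $(\mathcal A)$, $m_0\ge\frac12$, $j>s/2$ and \eqref{flash}. Also $M_0$ is strictly controlled.

\noindent{\rm(2)} Every Maxwellian $M\le b$ with density at least $\frac12$ is supersonic, and $\cE(M|M_0)>0$ unless $M=M_0$.
\end{lemma}
\begin{proof}
(1) In this proof moments are taken in $\xi$, and $O(1/s)$ denotes terms bounded by $C(b)/s$. For $\varphi=1,\xi_1,|\xi|^2,|\xi|^4$ we have
\[
s^{-1}\int v_1\varphi h=\int\varphi h+O(1/s).
\]
At $x=-L$ this equals $\int\varphi M_0+O(1/s)$, because $h=M_0$ for $\xi_1>-s$. Also
\[
0\le s^{-1}\int_{-L}^x\cS=s^{-1}\big(J_1(-L)-J_1(x)\big)\le1+O(1/s).
\]
The conservation laws \eqref{cons} then give, up to errors $O(1/s)$,
\[
j/s=1,\qquad m_0=1,\qquad\int\xi h=0,\qquad3\le m_2\le3+2q.
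\]
Assume that all errors are below $1/10$, and take $C_0=5+2q$.

Replacing $r$ by $r_q$ increases $\mathbb E|V+r\sigma|^4$ by at most $C(1+|w|^2+|w_*|^2)$. By Lemma \ref{povzner}, the quantity $Y=s^{-1}\int v_1|\xi|^4h$ therefore satisfies
\[
sY'\le-\tfrac1{12}m_5+C(1+m_3)\le C-\tfrac1{24}m_5,
\]
with $C=C(q)$. Since $|Y-m_4|\le1$ and $Y(-L)\le16$, we get $m_4\le C(q)$. For any $\xi_0$, H\"older's inequality gives
\[
\tfrac12\br{\xi_0}^2\le\int|\xi-\xi_0|^2h\le\Big(\int|\xi-\xi_0|h\Big)^{2/3}\big(C\br{\xi_0}^4\big)^{1/3}.
\]
So $\nu\ge2\nu_0\br\xi$, with $\nu_0$ depending only on $q$. The same bounds hold for $h=M_0$. These constants determine $b$, and we then choose $s_1$ to make the errors small.

For \eqref{flash}, use Lemma \ref{growth} with $\mu=\min\{1,\nu_0/2\}$. At a point $x$ where $S$ is attained,
\[
J_2(x)=s\rho_2(x)+\int\xi_1f_2\ge(s-C)Se^{\mu(x+L)}.
\]
The second bound of that lemma then gives $J_2(-L)\ge S$ for large $s$.

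(2) The parameters $(\rho,u-s,T)$ of $M$ lie in a compact subset of $(0,\infty)\times\R\times(0,\infty)$ that does not depend on $s$. On this set $|(u-s)(\rho T-1)|\le C\mathcal H$. By \eqref{EM}, $\cE(M|M_0)\ge(u-C)\mathcal H$. Both claims follow for large $s$.
\end{proof}

\subsection{Solutions in a slab}
From now on $[p]\le\alpha_0$ and $L\ge L_0$ in (S), and $s\ge s_1$ in (H).

\begin{proposition}\label{slab}
In {\rm(H)} there is an admissible flow with $J_2(0)=z_0s$. In {\rm(S)} there are two such flows, which satisfy respectively
\begin{align}
&\Theta>-2\epsilon\ \text{ on }[-L,L],\label{weak}\\
&\Theta>-3\epsilon\ \text{ on }[-L,0],\qquad\Theta<-\epsilon\ \text{ on }[0,L].\label{strong}
\end{align}
\end{proposition}
\begin{proof}
Consider a fixed point of $\Phi_t$ in $\overline\cO$.

Let $0<t\le1$. There is no reaction, so $z=0$. After rescaling $x$, the function $h$ is an inert flow with inflow $M_0$ at both ends. Then $\cE(h|M_0)$ is nonincreasing, nonpositive at the left end and nonnegative at the right end. Hence it vanishes, $h(-L)=M_0$ and $D=0$. So $h\equiv M_0$, and the fixed point lies in $\cO$.

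Let $1\le t\le2$. In (H) the fixed point lies in $\cO$ by Lemma \ref{lemH}. In (S) we have $\lambda=1$, so $\Theta(L)\ge0$ by \eqref{ends}. Lemma \ref{lemS}(2) gives \eqref{weak}, and parts (1) and (3) of that lemma show that the fixed point lies in $\cO$. In both regimes Lemma \ref{alt} yields a fixed point of $\Phi_2$.

In (S) the map $\Phi_3$ has no fixed point in $\overline\cO$. Indeed, such a point would have $P\ge\Lambda\int_{v_1<0}v_1^2M_\zeta>s^2+2$, although $|F(-L)-F_0|\le\epsilon_0$. By Lemma \ref{alt}, some $\Phi_t$ with $2<t<3$ has a fixed point on $\partial\cO$. By Lemma \ref{lemS}(1) and (3), it satisfies $(\mathcal A)$ and $(\mathcal B)$. Therefore $\Theta(0)=-2\epsilon$, and Lemma \ref{lemS}(2) gives \eqref{strong}.

All these fixed points have $t\ge2$, so they solve \eqref{eq} with the given $p$, and
\[
\delta=\pr\big(\delta+z_0-J_2(0)/s\big).
\]
If $J_2(0)>z_0s$, then $\delta=0$. Hence $J_2(-L)\le0$, and \eqref{flash} gives $f_2\equiv0$, a contradiction. If $J_2(0)<z_0s$, then $\delta=1$. Hence $J_1(0)\le J_1(-L)\le0$ and $J_2(0)\ge j>s/2$, again a contradiction. So $J_2(0)=z_0s$.
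\end{proof}

\section{Passage to the whole line}
\begin{proof}[Proof of Theorem \ref{slow}{\rm(1)} and Theorem \ref{high}]
We fix $p$ and $s$, and let $L\to\infty$ in Proposition \ref{slab}. All limits are taken along subsequences, by Lemma \ref{comp}. We have $J_2\ge0$ by \eqref{flash} and \eqref{cons}, and every limit has $j>s/2\ge z_0s$.\smallskip

\noindent\emph{Step 1: Complete combustion.} For any flow on an unbounded interval, $J_2$ is monotone and bounded. So every limit of its translates at an infinite end has $\cS\equiv0$. By Lemma \ref{pos} and $p\not\equiv0$, one of the two components of that limit vanishes identically. Hence $J_2$ tends to $0$ or to $j$ at each infinite end.\smallskip

\noindent\emph{Step 2: The inlet.} Translate the slab solutions so that the inlet is at $0$. The limit is a flow on $[0,\infty)$ with $0\le J_2\le z_0s<j$. By Step 1 and monotonicity, $J_2\equiv0$, and \eqref{flash} gives $f_2\equiv0$. So $h$ is an inert flow with inflow $M_0$. It tends to a Maxwellian $M$ with $\cE(M|M_0)\le0$.

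In (S) we also have $\cE(M|M_0)\ge-3\epsilon$, by \eqref{weak} or \eqref{strong}, so \eqref{gap} gives $M=M_0$. In (H) the same follows from Lemma \ref{lemH}(2). We conclude that
\[
J_2(-L)\to0,\qquad F(-L)\to F_0\qquad\text{as }L\to\infty.
\]

\noindent\emph{Step 3: The end states.} Without translation, the slab solutions converge to a flow $f$ on $\R$ with $j=s$ and $J_2(0)=z_0s$. By Step 1, $z=J_2/s$ increases from $0$ to $1$. By Step 2, the flux at $x$ is $F_{z(x)}$. In (S), \eqref{weak} or \eqref{strong} holds on $\R$ with non-strict inequalities.

A limit of translates of $f$ at $-\infty$ is an inert flow on $\R$ with $f_2=0$ and flux $F_0$. At $+\infty$ it is an inert flow with $f_1=0$ and flux $F_1$. By Lemma \ref{Hthm}, such a flow tends at both ends to Maxwellians with that flux, and it is constant if they agree. Recall that
\[
\cE(M_z|M_z)=0,\qquad\cE(\widetilde M_z|M_z)<-3\epsilon\quad\text{in (S)}.
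\]
Under \eqref{weak} the subsonic Maxwellians are excluded, and in (H) they are excluded by Lemma \ref{lemH}(2). In these cases the limits are $(M_0,0)$ and $(0,M_1)$. Under \eqref{strong}, $\widetilde M_0$ is excluded at $-\infty$ and $M_1$ is excluded at $+\infty$. The limits are then $(M_0,0)$ and $(0,\widetilde M_1)$.\smallskip

\noindent\emph{Step 4: Regularity.} By \eqref{mild},
\[
f_i(x,v)=\int_0^\infty\exp\Big(-\int_0^t\nu(x-\tau v_1,v)\,d\tau\Big)G_i(x-tv_1,v)\,dt.
\]
This formula extends $f_i$ continuously to $v_1=0$, and $f_i>0$ by Lemma \ref{pos}. As $x\to\pm\infty$, the functions $G_i$ and $\nu$ converge locally uniformly in $v$, and hence so does $f_i$. Since $h\le b$, the convergence holds in every norm $\|\cdot\|_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}{\rm(2)}]
Let $f^\alpha$ be the wave obtained from \eqref{strong} for $p=\alpha p_0$. The bounds $h\le b$ and \eqref{ctrl} do not depend on $\alpha$. The functions $Z^\alpha(X)=J_2(X/\alpha)/s$ have derivative $\cS/(\alpha s)$, which is uniformly bounded. So they converge locally uniformly, along a subsequence, to a function $Z$ with $Z(0)=z_0$.

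Fix $X\ne0$. Any limit of $f^\alpha(X/\alpha+\cdot)$ is an inert flow on $\R$ with flux $F_{Z(X)}$. It has $\Theta\ge-3\epsilon$ if $X<0$, and $\Theta\le-\epsilon$ if $X>0$. As in Step 3, $h\equiv N_X$. By Lemma \ref{liou}(1), $f_2\equiv Z(X)N_X$. Dominated convergence shows that $Z$ solves \eqref{ZND}. The right side of \eqref{ZND} is Lipschitz in $Z$ on each side of $X=0$. Hence $Z$ is unique and the whole family converges.
\end{proof}

\section{Fast reaction}
We show that for $s\le2$ the product multiplies in the fresh gas faster than the flow can carry it away.

\begin{proof}[Proof of Theorem \ref{fast}]
All velocities are taken relative to the fresh gas, so that $M=M_0$ is the standard Gaussian. By \eqref{carl},
\[
G_2(\xi)\ge\int k(\xi,w)f_2(w)\,dw,\qquad k(\xi,w)=\frac2{\pi|w-\xi|}\int_{\Pi(\xi,w)}f_1(w_*)\,p(2r)\frac r{r_q}\,dS(w_*).
\]
Let $k_*$ be this kernel for $f_1=M$, $p\equiv1$ and $q=0$. For a kernel $k$ and a function $\mu\ge0$, put
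\[
\mathcal I(k,\mu)=\iint\sqrt{k(\xi,w)k(w,\xi)\mu(\xi)\mu(w)}\,d\xi\,dw.
\]

\noindent\emph{Step 1: A test function.} Since $M(w)M(w_*)$ depends only on $V$ and $r$, there is $c_0>0$ such that
\begin{align*}
\iint k_*(\xi,w)M(w)\varphi(w)\psi(\xi)\,dw\,d\xi&=2c_0\iint e^{-|V|^2-r^2}r^3\,\mathbb E\varphi(V+r\sigma)\,\mathbb E\psi(V+r\sigma)\,dV\,dr,\\
\int\nu_MM\varphi\,d\xi&=c_0\iint e^{-|V|^2-r^2}r^3\,\mathbb E\varphi(V+r\sigma)\,dV\,dr.
\end{align*}
In particular $k_*(\xi,w)M(w)$ is symmetric. So for $\mu=Me^{-2\xi_1}$, the number $\mathcal I(k_*,\mu)$ is the first integral with $\varphi=\psi=e^{-\xi_1}$. Hence $\mathcal I(k_*,\mu)-\int\nu_M\mu$ is a positive multiple of
\[
\int_0^\infty e^{-r^2}\Big(2r\sinh^2r-\frac{r^2}2\sinh2r\Big)dr=\frac14\Big(\int_0^\infty e^{-r^2}\sinh2r\,dr-1\Big)>0.
\]
Here we integrated by parts and used $\sinh2r>2r$. Now replace $\mu$ by its restriction to a ball $\mathcal B$ centred at $-2e_1$, of radius at least $2$. If the ball is large, there is $\theta\in(0,1)$ such that
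\begin{equation}\label{test}
(1-\theta)\,\mathcal I(k_*,\mu)>\int\nu_M\mu,\qquad\int(\xi_1+2)\mu=0.
\end{equation}

\noindent\emph{Step 2: A differential inequality.} Suppose that the theorem is false. Then for every $n$ there is a detonation with $s\le2$, $q\le1/n$, and $p\ge1-1/n$ on $[1/n,\infty)$. On some half-line $x\le x_n$ it satisfies
\[
f_2\le1,\qquad f_1\ge(1-\tfrac1n)M1_{|\xi|\le n},\qquad\nu\le\nu_M+\tfrac1n\ \text{ on }\mathcal B.
\]
Let $k_n\le k$ be the kernel obtained by replacing $f_1$ with this lower bound. Then $k_n\to k_*$ uniformly on compact sets away from the diagonal. By Fatou's lemma and \eqref{test}, we can fix $n$ so that, for $x\le x_n$,
\[
(1-\theta)\,\mathcal I(k_n,\mu)\ge\int\nu\mu,\qquad k_n\ge c\ \text{ on }\Delta=\{(\xi,w)\in\mathcal B^2:|\xi-w|\ge\tfrac12\}.
\]
Put $g=\log f_2$ and $Y=\int(s+\xi_1)\mu g\,d\xi$. This function is $C^1$ on $\R$, because $f_2$ is continuous and positive. For $x\le x_n$, equation \eqref{eq} gives
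\[
Y'\ge\iint\mu(\xi)k_n(\xi,w)e^{g(w)-g(\xi)}\,d\xi\,dw-\int\nu\mu.
\]
By symmetrization and the inequality of arithmetic and geometric means, the double integral is at least $\mathcal I(k_n,\mu)$. We use this for a fraction $1-\theta$ of it, and the lower bound on $k_n$ for the rest. This yields
\[
Y'\ge c\iint_\Delta\cosh\big(g(\xi)-g(w)\big)\,d\xi\,dw\ge c\big(1+\|g-\bar g\|_{L^2(\mathcal B)}^2\big),
\]
where $\bar g$ is the mean of $g$ over $\mathcal B$. The last step holds because, for any two points of $\mathcal B$, at least half of $\mathcal B$ lies at distance $\frac12$ or more from both.

Since $s\le2$ and $\bar g\le0$, the second relation in \eqref{test} gives
\[
Y=(s-2)\,\bar g\int\mu+\int(s+\xi_1)\mu\,(g-\bar g)\ge-C\|g-\bar g\|_{L^2(\mathcal B)}.
\]
Hence $Y'\ge c\,(1+\min\{Y,0\}^2)$ on $(-\infty,x_n]$. As $x$ decreases, $Y$ becomes negative and then reaches $-\infty$ at a finite point. This is a contradiction.
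\end{proof}

\end{document}
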